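\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\Qp}{\Q_p}
\newcommand{\Zp}{\Z_p}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}

\title[Non-degeneracy of $p$-adic heights of cycles]{On the non-degeneracy of $p$-adic heights of algebraic cycles in families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

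\begin{abstract}
The cyclotomic $p$-adic height pairing on homologically trivial cycles is expected to be non-degenerate. We prove this, in any codimension, on the span of topologically independent cycles for $100\%$ of the ordinary fibres of a family over a rational base. The fibres are assumed to satisfy a consequence of the weight-monodromy conjecture. For a single cycle we obtain a power saving. It follows unconditionally that the Gross--Schoen cycle has non-zero $p$-adic height for $100\%$ of ordinary plane curves of degree at least $4$, and on a Zariski dense subset of $\cM_g$ for all $g\ge3$ and all odd $p$. We also obtain non-degeneracy in arbitrarily large rank for one-cycles on threefolds in $\PP^4$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent Heights of algebraic cycles are expected to govern the leading terms of L-functions, both complex and $p$-adic. Positivity explains, at least conjecturally, why a real height is non-zero. No such explanation is available for a $p$-adic height.

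Schneider conjectured that the cyclotomic $p$-adic height pairing on an ordinary abelian variety is non-degenerate (cf.\ \cite{Sc}). Perrin-Riou and Nekov\'a\v r extended the pairing to cycles of any codimension (cf.\ \cite{PR}, \cite{Ne1}), and the same is expected there. In this article, we prove the non-degeneracy for almost all specialisations of a family of cycles. Our main interest is in codimension at least two.

The setting is the following. Let $p$ be an odd prime and $U\subset\PP^n_\Q$ the complement of a hypersurface. Let $f\colon X\to U$ be smooth and projective of pure relative dimension $\nu\ge 2r-1$, with a relatively ample class $L$. The fibres need not be connected. Let $V$ be the primitive part of $R^{2r-1}f_*\Qp(r)$. It carries the perfect alternating pairing
\[\psi\colon V\times V\to\Qp(1),\qquad \psi(a,b)=\mathrm{Tr}(a\cup b\cup L^{\nu-2r+1}).\]
Let $Z_1,\dots,Z_m\in\CH^r(X)_\Q$ be homologically trivial on the fibres, with Abel--Jacobi classes $z_1,\dots,z_m$ lying in $H^1(U,V)$. Let $\Omega\subset U(\Qp)$ be non-empty, compact and open. We make three hypotheses.
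\begin{itemize}
\item[(wt)] $H^0(\Q_q,V_t)=0$ for all $t\in U(\Q)$ and all primes $q\neq p$.
\item[(ord)] There is a finite Galois extension $K/\Qp$ over which, for all $t\in\Omega$, the fibre $X_t$ has good reduction and $V_t$ is ordinary.
\item[(ind)] The images of $z_1,\dots,z_m$ in $H^1(U(\C),V)$ are linearly independent.
\end{itemize}
Here ordinary means that there is a stable decreasing filtration with inertia acting on the $i$-th graded piece by the $i$-th power of the cyclotomic character. The first two hypotheses are the usual ones under which the canonical height is defined. The weight-monodromy conjecture implies (wt). In particular, (wt) holds for products of curves (cf.\ \cite[IX]{SGA7}) and for smooth hypersurfaces (cf.\ \cite[Thm.~9.6]{Sz}).

For a rational point $t\in\Omega$, let $h(t)$ be the $m\times m$ matrix of cyclotomic $p$-adic heights of the cycles $Z_{j,t}$, and put $R_p(t)=\det h(t)$. Let $R$ be the determinant of the cup products of the $z_j$ over a general complex line in $\PP^n$. It is a non-zero rational number (cf.\ Proposition \ref{geom}). Let $\Omega(B)$ be the set of rational points of $\Omega$ of naive height at most $B$. Its cardinality is asymptotic to a positive multiple of $B^{n+1}$.

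\begin{thmA}
Suppose that \textup{(wt)}, \textup{(ord)} and \textup{(ind)} hold.
\begin{enumerate}
\item For every integer $k\ge0$,
\[\limsup_{B\to\infty}\frac{\#\{t\in\Omega(B): v_p(R_p(t))>v_p(R)+m(k+1)\}}{\#\Omega(B)}\le\frac{m}{p^{k+1}}.\]
In particular, the height pairing is non-degenerate on the span of $Z_{1,t},\dots,Z_{m,t}$ for $100\%$ of the rational points $t\in\Omega$.
\item If $m=1$, there exists $\delta>0$ such that
\[\#\{t\in\Omega(B):h(t)=0\}=O(B^{n+1-\delta}).\]
\end{enumerate}
\end{thmA}

Here is an outline of the argument. Each prime $q\ne p$ contributes a multiple of $\log_pq$ to $h(t)$, and the primes which contribute vary irregularly with $t$. Let $\Delta_1\cdots\Delta_s=0$ be the boundary of $U$, and let $x$ be a primitive integral vector representing $t$. Suppose that $x$ reduces modulo $q$ to a smooth point of the boundary, so that exactly one factor $\Delta_i(x)$ vanishes. We show that the multiple is then $\ord_q\Delta_i(x)$ times a matrix $\mu_i$ which depends neither on $q$ nor on $x$. Up to corrections which a sieve controls, these terms add up to $\sum_i\mu_i\log_p\Delta_i(x)$.

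The local height at $p$ is never computed. We only prove that it is H\"older continuous in $t$. Now multiply $x$ by a $p$-adic unit $u$. The point $t$ does not move, while the above sum changes by $M\log_pu$, where $M=\sum_i\mu_i\deg\Delta_i$. Hodge theory shows that $M$ is a definite rational matrix. The regulator is thus a polynomial of degree $m$ in $\log_pu$, and the theorem follows from the $p$-adic equidistribution of the vectors $x$.

Our main application concerns the canonical Gross--Schoen cycle on the cube of a curve (cf.\ \cite{GS}, \cite{Zh}).

\begin{thmB}
Let $p$ be an odd prime.
\begin{enumerate}
\item Let $d\ge4$. Order the plane curves of degree $d$ over $\Q$ whose equation is smooth and ordinary modulo $p$ by the size of the coefficients. The Gross--Schoen cycle has non-zero $p$-adic height for $100\%$ of them, with a power saving in the number of exceptions.
\item Let $g\ge3$. The curves of genus $g$ over number fields of degree at most some $C(g,p)$, which have good ordinary reduction above $p$ and whose Gross--Schoen cycle has non-zero $p$-adic height, are Zariski dense in $\cM_g$.
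\end{enumerate}
\end{thmB}

We also obtain non-degeneracy in rank $d-1$ for differences of lines on threefolds of degree $d$ in $\PP^4$ (cf.\ Proposition \ref{lines}).

We briefly discuss earlier work. Bertrand proved the non-vanishing of the height for CM elliptic curves over $\Q$ by transcendence methods (cf.\ \cite{Bt}). Generic non-vanishing in anticyclotomic families is due to Burungale--Disegni for CM abelian varieties, and to Disegni for more general CM motives (cf.\ \cite{BuD}, \cite[\S1.5.2]{Di}). For modular forms, one can compare two splittings of the Hodge filtration and show, under suitable hypotheses, that at least one of the two heights is non-zero (cf.\ \cite{AKS} and the references there). Gao--Zhang proved the generic positivity of the real height of the Gross--Schoen cycle (cf.\ \cite{GZ}), which gives no information on its $p$-adic height. We know of no earlier non-vanishing result for the $p$-adic height in the situations of Theorem B and Proposition \ref{lines}.

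The closest precedent is the work of Wuthrich \cite{Wu}. Following Silverman and Tate (cf.\ \cite{Si}, \cite{Ta}), he studied the $p$-adic variation of the height along sections of an elliptic surface. He showed that non-degeneracy can then be checked for almost all members of a family at once. Theorem A applies in any codimension and requires no $p$-adic computation. Mixed extensions in families also appear in the quadratic Chabauty method (cf.\ \cite{BD}). Our corrections are analogues of Hain's height jumps (cf.\ \cite{Ha}, \cite{BHJ}), and Lemma \ref{disc} is a quantitative form of Kisin's local constancy (cf.\ \cite{Ki}).

Theorem A does not prove the non-degeneracy conjecture itself. It says nothing about a prescribed fibre, or about Selmer classes outside the span of the given cycles. Note that (ind) excludes constant families, for which the conclusion would be a statement about a prescribed fibre.

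In \S2, we recall the local description of the height and construct a mixed extension over the base. In \S3.1--3.3, we study the local heights and the matrix $M$. Theorem A is deduced in \S3.4--3.5. The applications are given in \S4.

\medskip
\noindent{\bf Notation.} The letter $q$ denotes a prime different from $p$, and $v$ an arbitrary prime. Let $G_v$ be the absolute Galois group of $\Q_v$ and $\epsilon$ the cyclotomic character. We normalise $v_p(p)=1$ and $\log_pp=0$. Kummer theory identifies $H^1(\Q_v,\Qp(1))$ with $\Q_v^\times\widehat\otimes\Qp$. On these groups we put $\ell_p=\log_p$ and $\ell_q=-\log_p(q)\ord_q$, so that $\sum_v\ell_v$ vanishes on $\Q^\times$.

Write $U=\{\Delta\ne0\}$, where $\Delta=\Delta_1\cdots\Delta_s$ is a product of pairwise non-proportional irreducible forms in $\Z[x_0,\dots,x_n]$. The points of $U$ represented by primitive vectors $x,x'$ are denoted by $t,t'$. Let $\widetilde\Omega\subset\Zp^{n+1}$ be the compact open set of primitive vectors above $\Omega$. Let $Y\subset\mathbf A^{n+1}_\Z$ be the subscheme defined by $\Delta$ and its partial derivatives. Fix a multiple $N$ of $p$ such that $X$, $L$ and the $z_j$ extend over $\cU=\PP^n_{\Z[1/N]}\setminus\{\Delta=0\}$, and such that $Y$ is flat over $\Z[1/N]$ with fibres of codimension at least two.

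\section{Cyclotomic height}

\noindent This section expresses the heights of all the fibres in terms of local systems on $\cU$.

\subsection{Mixed extensions}\label{mixed}
We recall the local decomposition of the height.

A \emph{mixed extension} of $(z_j,z_k)$ is a representation, or a local system, $E$ with a filtration $\Qp(1)\subset E_1\subset E$ and identifications $E_1/\Qp(1)=V$ and $E/E_1=\Qp$, such that $E/\Qp(1)$ has class $z_j$ and $E_1$ is dual to the extension with class $z_k$. Isomorphisms are required to respect the filtration and to be the identity on $\Qp(1)$ and $\Qp$. To a mixed extension $E$ of $G_v$-modules at a point $t$ we attach a class $[E]_v\in H^1(\Q_v,\Qp(1))$.

Suppose that $v=q$ and $t\in U(\Q)$. By (wt), local duality and the Euler characteristic formula, $H^i(\Q_q,V_t)=0$ for all $i$. Hence $E_1\simeq\Qp(1)\oplus V_t$. Moreover $1\in\Qp$ has a lift $e\in E$ which is invariant modulo $\Qp(1)$, and $e$ is unique modulo $\Qp(1)$. Let $[E]_q$ be the class of $g\mapsto ge-e$.

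Suppose that $v=p$ and $t\in\Omega$. Let $V^+\subset V_t$ be the step of the ordinary filtration made of the characters $\epsilon^i$ with $i\ge1$. It is $G_p$-stable and is its own annihilator under $\psi$. Let $E^+\subset E_1$ be its preimage. The crystalline Frobenius of $V_t$ over $K$ is pure of weight $-1$. Thus $H^0(\Qp,V_t/V^+)=0$ and $H^1_f(\Qp,V_t)=H^1_g(\Qp,V_t)$. Abel--Jacobi classes lie in the latter group (cf.\ \cite[Thm.~B]{NN}). As $V_t/V^+$ has no invariants and no tangent space, $H^1_f(\Qp,V_t/V^+)=0$. So $z_{j,t}$ and $z_{k,t}$ vanish in $H^1(\Qp,V_t/V^+)$. It follows that $1$ has a lift $e\in E$ invariant modulo $E^+$, unique modulo $E^+$, and that there is a unique equivariant retraction $\sigma\colon E^+\to\Qp(1)$. Let $[E]_p$ be the class of
\begin{equation}\label{cocycle}
g\mapsto\sigma(ge-e).
\end{equation}

Let $t\in\Omega$ be rational, and let $E$ be a global mixed extension of $(z_{j,t},z_{k,t})$ unramified at almost all primes. Up to a universal sign, the canonical cyclotomic height is
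\begin{equation}\label{height}
h(t)_{jk}=\sum_v\ell_v([E]_v)
\end{equation}
(cf.\ \cite[\S4 and \S6]{Ne1}, \cite[Ch.~11]{Ne2}). At $p$, this is the local height for the splitting of the Hodge filtration given by $D_{\mathrm{dR}}(V^+)$, whose Frobenius-equivariant lift to $E_1$ is $D_{\mathrm{dR}}(\ker\sigma)$.

\subsection{A mixed extension over the base}
We show that the extensions in \eqref{height} can be chosen in a family.

\begin{prop}\label{exist}
For all $j,k$, there is a mixed extension $\cE$ of $(z_j,z_k)$ which is lisse on $\cU$.
\end{prop}

\begin{proof}
We first work over $\Q$, with continuous \'etale cohomology (cf.\ \cite{Ja}). The Leray spectral sequence of $f$ is multiplicative. So $z_k\cup z_j\in H^2(U,\Qp(1))$ is, up to sign, the class of the divisor $f_*(Z_k\cdot Z_j\cdot L^{\nu-2r+1})$. It vanishes because $\Pic U$ is finite.

The group $\Pic\cU$ is also finite, so the Kummer sequence identifies $H^2(\cU,\Qp(1))$ with the rational Tate module of $\Br\cU$. As $\cU$ is regular, $\Br\cU$ injects into $\Br U$. Hence $z_k\cup z_j$ vanishes on $\cU$. Let $\pi=\pi_1(\cU)$. The maps $H^2(\pi,\mu_{p^a})\to H^2(\cU,\mu_{p^a})$ are injective and the groups $H^1(\pi,\mu_{p^a})$ are finite. Thus $z_k\cup z_j$ vanishes in $H^2(\pi,\Qp(1))$.

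Choose cocycles representing $z_j,z_k$ and a continuous cochain $b$ with $db=-z_k\cup z_j$. Then
\[g(\alpha,w,\beta)=\big(\epsilon(g)\alpha+\psi(z_k(g),gw)+\beta b(g),\ gw+\beta z_j(g),\ \beta\big)\]
is an action of $\pi$ on $\Qp(1)\oplus V\oplus\Qp$, and it defines $\cE$.
\end{proof}

We fix such an $\cE$ for each pair $(j,k)$, together with a stable lattice $\cT\subset\cE$. We enlarge $N$ so that it is divisible by the order of the monodromy group of each $\cT/p$. The indices $(j,k)$ are suppressed from now on, and matrix statements are proved entry by entry. Put
\[c_q(t)=\ord_q[\cE_t]_q,\qquad c_p(t)=\log_p[\cE_t]_p.\]
Then \eqref{height} reads
\begin{equation}\label{sum}
h(t)=c_p(t)-\sum_qc_q(t)\log_pq.
\end{equation}

\section{Proof of Theorem A}

\noindent In \S3.1--3.3, we analyse the terms of \eqref{sum}. The two parts of the theorem are proved in \S3.4 and \S3.5.

\subsection{Local heights I}
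This subsection bounds the variation of the local heights with $t$.

We use two facts about finite \'etale covers of a closed disc over $\C_v$.
\begin{itemize}
\item[(a)] A Galois cover of degree prime to $v$ is split (cf.\ \cite[\S6.3]{Be}).
\item[(b)] Given $d$ and $v$, there is an integer $a$ such that every cover of $\{|y|\le1\}$ of degree at most $d$ is split over $\{|y|\le|v|^a\}$ (cf.\ \cite{DR}, \cite[Thm.~2.1]{Lu}).
\end{itemize}

\begin{lm}\label{disc}
There are integers $a_v\ge0$, with $a_v=0$ for $v\nmid N$, having the following property. Let $x,x'\in\Z_v^{n+1}$ be primitive, with $\Delta(x)\ne0$, and put $w=\ord_v\Delta(x)+1$.
\begin{enumerate}
\item If $v=q$ and $x'\equiv x\bmod q^{w+a_q}$, then $\cE_t\simeq\cE_{t'}$ as mixed extensions of $G_q$-modules.
\item If $v=p$ and $x'\equiv x\bmod p^{w+ka_p}$, then there is a filtered $G_p$-isomorphism $\cT_t/p^k\simeq\cT_{t'}/p^k$ which is the identity on the two outer graded pieces.
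\end{enumerate}
\end{lm}

\begin{proof}
Write $x'=x+v^au$ with $u\in v^w\Z_v^{n+1}$, where $a=a_q$ in (1) and $a=ka_p$ in (2). For $y\in\C_v$ with $|y|\le1$, we have $|\Delta(x+yu)|=|\Delta(x)|$. So $y\mapsto x+yu$ maps the closed unit disc into $U$, and it sends $0$ and $v^a$ to $t$ and $t'$.

Let $G$ be the monodromy group of $\cT$ and $G(k)$ the kernel of its action on $\cT/p^k$. For $k\ge1$, the quotients $G(k)/G(k+1)$ are $p$-groups of bounded order. If $v\nmid N$, then every $G/G(k)$ has order prime to $v$, and $\cT$ is constant on the unit disc over $\C_v$ by (a). If $v=q$ divides $N$, then (b) makes $\cT/p$ constant on a disc of some fixed radius $|q|^{a_q}$, and (a) makes $\cT$ constant there. If $v=p$, then $k$ successive applications of (b) make $\cT/p^k$ constant on the disc of radius $|p|^{ka_p}$, for a suitable fixed $a_p$.

In each case, evaluating global sections at $0$ and at $v^a$ identifies the two fibres. This identification is $G_v$-equivariant and functorial in the sheaf. It therefore respects the filtration and is the identity on the outer pieces.
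\end{proof}

\begin{lm}\label{holder}
There are integers $a,c>0$ such that, for all $k\ge0$ and $x,x'\in\widetilde\Omega$,
\[x\equiv x'\bmod p^{ak+c}\quad\Longrightarrow\quad c_p(t)\equiv c_p(t')\bmod p^k.\]
\end{lm}

\begin{proof}
By compactness, we may work near a fixed point $t_0\in\Omega$. Choose $\gamma$ in the inertia group of $K$ with $\epsilon(\gamma)$ of infinite order. For $t\in\Omega$, the eigenvalues of $\gamma$ on $E=\cE_t$ are among the $\epsilon(\gamma)^i$ with $1-r\le i\le r$. The subspace $E^+$ is the sum of the generalised eigenspaces with $i\ge1$. The projector $\Pi$ onto the sum of the others is a polynomial in $\gamma$ which does not depend on $t$.

The vector $e$ of \S\ref{mixed} may be taken to be the solution of the linear system
\[e\mapsto1\in E/E_1,\qquad \Pi e=e,\qquad \Pi(g-1)e=0\quad(g\in G_p).\]
The solution is unique since $H^0(\Qp,V_t/V^+)=0$. The same system for $E^*(1)$ yields a linear form on $E$ whose restriction to $E^+$ is $\sigma$.

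We use bases of the lattices which are adapted to the filtration and induce fixed bases on the outer pieces. Let $\rho_t$ be the resulting matrix representation of $G_p$. At $t_0$, finitely many of the equations suffice for uniqueness. By Cramer's rule, $e$ and $\sigma$ are given by fixed rational functions of finitely many matrices $\rho_t(g)$ whenever $\rho_t$ is close to $\rho_{t_0}$. These functions are regular at $\rho_{t_0}$, so they are bounded and Lipschitz near it.

By Lemma \ref{disc}(2), for $t$ near $t_0$ we can choose the basis so that $\rho_t$ is as close to $\rho_{t_0}$ as needed. If $x'\equiv x\bmod p^{w+ka_p}$, we can further arrange that $\rho_{t'}\equiv\rho_t\bmod p^k$. For large $k$, the cocycles \eqref{cocycle} at $t$ and $t'$ then differ by a cocycle with values in $p^{k-c'}\Zp(1)$, where $c'$ is a constant. To conclude, note that $w$ is bounded on $\widetilde\Omega$ and that $\log_p$ is integral on $H^1(\Qp,\Zp(1))$.
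\end{proof}

\subsection{Local heights II}
We now compute $c_q(t)$ when $x$ avoids the singularities of the boundary modulo $q$.

Let $E$ be filtered as in \S\ref{mixed}, and let $\cN\colon E\to E(-1)$ be a monodromy logarithm. We call $\cN$ \emph{good} if some lift $e$ of $1$ has $\cN e\in\Qp(1)(-1)=\Qp$, and if this number is the same for all such lifts. We then denote it by $\mu(\cN)$. For a non-zero integer $a$, the operator $a\cN$ is good if and only if $\cN$ is, and $\mu(a\cN)=a\mu(\cN)$.

Let $\cN_i$ be the logarithm of the monodromy of $\cE$ at a geometric generic point of $\{\Delta_i=0\}$, that is, the derivative of the action of the factor $\Zp(1)$ of inertia.

\begin{prop}\label{tame}
Each $\cN_i$ is good. Put $\mu_i=\mu(\cN_i)$. Let $x\in\Z^{n+1}$ be primitive with $\Delta(x)\ne0$, and let $q\nmid N$ be a prime with $x\bmod q\notin Y$. Then
\[c_q(t)=\sum_i\mu_i\ord_q\Delta_i(x).\]
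\end{prop}

\begin{proof}
If $q\nmid\Delta(x)$, then $\cE_t$ is unramified at $q$ and both sides vanish. Otherwise $q$ divides exactly one $\Delta_i(x)$, and the boundary is smooth at the reduction of $t$.

Let $A$ be the strict henselisation of $\PP^n_\Z$ at that reduction. A local equation $\varpi$ of $\{\Delta_i=0\}$ is part of a regular system of parameters of $A$. The sheaf $\cE$ is tame along $\varpi=0$, because the generic point of this divisor has characteristic zero. By Abhyankar's lemma (cf.\ \cite[XIII, \S5]{SGA1}), the fundamental group of $A[1/\varpi]$ acts through the Kummer quotient $\prod_{l\ne q}\Z_l(1)$ attached to $\varpi$. Inertia at the generic point of $\varpi=0$ surjects onto this quotient, so the logarithm of the action is $\cN_i$. The point $t$ maps the inertia group of $\Q_q$ to this quotient by $\ord_q\Delta_i(x)$ times the tame character. Hence the monodromy logarithm of $\cE_t$ at $q$ is
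\[\cN_t=\ord_q\Delta_i(x)\cdot\cN_i.\]

The lift $e$ of \S\ref{mixed} satisfies $\cN_te=c_q(t)$. Since $E_1\simeq\Qp(1)\oplus V_t$ as a $G_q$-module, any $u\in E_1$ with $\cN_tu\in\Qp(1)(-1)$ has $\cN_tu=0$. Thus $\cN_t$ is good and $\mu(\cN_t)=c_q(t)$.

This proves the formula, and it shows that $\cN_i$ is good as soon as one such pair $(q,x)$ exists for the index $i$. To find one, take a smooth algebraic point of the boundary lying on $\Delta_i=0$. Reduce it at a large prime of degree one, and lift the reduction to a primitive integral vector with $\Delta(x)\ne0$.
\end{proof}

\subsection{Geometric height}
This subsection identifies the matrix
\[M=\sum_i\mu_i\deg\Delta_i.\]

Let $\Lambda\subset\PP^n(\C)$ be a general line, and let $\jmath\colon\Lambda^\circ=\Lambda\cap U(\C)\to\Lambda$ be the inclusion. Let $V_\Q$ be the Betti form of $V$, and put $H=H^1(\Lambda,\jmath_*V_\Q)$. It is the image of $H^1_c(\Lambda^\circ,V_\Q)$ in $H^1(\Lambda^\circ,V_\Q)$, and $\psi$ induces a symmetric cup product $\langle\ ,\ \rangle$ on it.

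By Zucker's theorem, $H$ is a pure Hodge structure of weight zero, polarised up to sign by $\langle\ ,\ \rangle$. Its inclusion in $H^{2r}(f^{-1}\Lambda^\circ,\Q(r))$, given by the Leray spectral sequence, is a morphism of mixed Hodge structures (cf.\ \cite[Thm.~7.12 and \S13--15]{Zu}).

\begin{prop}\label{geom}
The classes $z_j$ lie in $H$, and $M=\pm(\langle z_j,z_k\rangle)_{j,k}$. This matrix is rational and definite. In particular, $\det M=\pm R\ne0$.
\end{prop}

\begin{proof}
The curve $\Lambda^\circ$ has $\deg\Delta_i$ punctures on $\Delta_i=0$. Let $P$ be one of them and $\gamma_P$ a small loop around it. As $\cN_i$ is good, $z_j$ vanishes on a subgroup of finite index in $\langle\gamma_P\rangle$, and hence on $\langle\gamma_P\rangle$. So $z_j\in H$. Choose a lift $e_P$ of $1$ with $\gamma_Pe_P-e_P\in\Qp(1)$. Under the complex trivialisation of $\Qp(1)$, we have
\[\gamma_Pe_P-e_P=\cN_ie_P=\mu_i.\]

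The $e_P$ trivialise $z_j$ at the punctures, and so define a lift $\tilde z_j\in H^1_c(\Lambda^\circ,V)$. Up to sign, $\langle z_j,z_k\rangle$ is the image of $\tilde z_j$ under the connecting map
\[H^1_c(\Lambda^\circ,V)\to H^2_c(\Lambda^\circ,\Qp(1))=\Qp\]
of the extension $\cE_1$. Compute compactly supported cohomology by the cone of the restriction to the loops $\gamma_P$. The extension $\cE$ lifts $z_j$ to a cocycle with values in $\cE_1$, and the $e_P$ lift its local trivialisations. The coboundary of this lift of $\tilde z_j$ has global component zero and local components $\pm(\gamma_Pe_P-e_P)$. The map $\bigoplus_PH^1(\gamma_P,\Qp(1))\to H^2_c(\Lambda^\circ,\Qp(1))$ is the sum. Therefore $\langle z_j,z_k\rangle=\pm M_{jk}$, with a sign independent of $(j,k)$.

The $z_j$ come from algebraic cycles, so they are rational classes of type $(0,0)$ in $H$. The map $\pi_1(\Lambda^\circ)\to\pi_1(U(\C))$ is surjective by the Lefschetz theorem. Thus the $z_j$ are independent in $H$ by (ind). The Hodge--Riemann relations now show that their Gram matrix is definite.
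\end{proof}

\subsection{Density}
Here we prove part (1) of Theorem A.

Define
\[F_p(x)=c_p(t)-\sum_i\mu_i\log_p\Delta_i(x),\qquad F_q(x)=\Big(\sum_i\mu_i\ord_q\Delta_i(x)-c_q(t)\Big)\log_pq.\]
The first function is defined on $\widetilde\Omega$, and the second on primitive integral vectors with $\Delta(x)\neq0$. For such a vector, let $S(x)$ be the finite set of primes $q\neq p$ such that $q\mid N$ or $x\bmod q\in Y$. By a \emph{$q$-ball} we mean a set
\[x+q^{\ord_q\Delta(x)+1+a_q}\Z_q^{n+1},\]
with $x\in\Z_q^{n+1}$ primitive and $\Delta(x)\ne0$. Each $\ord_q\Delta_i$ is constant on a $q$-ball. So the $q$-balls partition the primitive vectors on which $\Delta$ does not vanish.

\begin{prop}\label{formula}
For a primitive integral vector $x\in\widetilde\Omega$, we have
\[h(t)=F_p(x)+\sum_{q\in S(x)}F_q(x).\]
The value $F_q(x)$ depends only on the $q$-ball of $x$. The function $F_p$ satisfies the estimate of Lemma \ref{holder}, for suitable $a$ and $c$, and
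\begin{equation}\label{scale}
F_p(ux)=F_p(x)-M\log_pu\qquad(u\in\Zp^\times,\ x\in\widetilde\Omega).
\end{equation}
\end{prop}

\begin{proof}
As $\Delta_i(x)$ is a non-zero integer, $\log_p\Delta_i(x)=\sum_q\ord_q\Delta_i(x)\log_pq$. So \eqref{sum} gives $h(t)=F_p(x)+\sum_qF_q(x)$. By Proposition \ref{tame}, $F_q(x)=0$ for $q\notin S(x)$. The next two assertions follow from Lemmas \ref{disc} and \ref{holder}, since $\log_p\Delta_i$ is Lipschitz on $\widetilde\Omega$. Finally, $ux$ and $x$ represent the same point and the $\Delta_i$ are homogeneous, which gives \eqref{scale}.
\end{proof}

\begin{lm}\label{measure}
Let $A$ be any $m\times m$ matrix over $\Qp$ and $k\ge0$. The set
\[W_{A,k}=\{x\in\widetilde\Omega: v_p(\det(F_p(x)+A))>v_p(R)+m(k+1)\}\]
is compact and open, and its relative Haar measure in $\widetilde\Omega$ is at most $mp^{-k-1}$.
\end{lm}

\begin{proof}
The first claim follows from the continuity of $F_p$. The group $\Zp^\times$ preserves $\widetilde\Omega$ and its measure. It therefore suffices to fix $x$ and to bound the proportion of $u\in\Zp^\times$ with $ux\in W_{A,k}$.

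Write $\log_pu=py$. As $p$ is odd, $y$ is uniformly distributed in $\Zp$. By \eqref{scale} and Proposition \ref{geom},
\[\det(F_p(ux)+A)=\pm p^mR\prod_{i=1}^m(y-\alpha_i)\]
for some $\alpha_i\in\overline\Q_p$. If $ux\in W_{A,k}$, then $v_p(y-\alpha_i)>k$ for some $i$. For each $i$, this confines $y$ to at most one class modulo $p^{k+1}$.
\end{proof}

We use Ekedahl's sieve in Bhargava's quantitative form (cf.\ \cite{Ek}, \cite[Thm.~3.3]{Bh}). Since $Y$ has codimension at least two, it gives for $T\ge N$
\begin{equation}\label{sieve}
\#\{x\in\Z^{n+1}:|x|\le B,\ x\bmod q\in Y\text{ for some }q>T\}\ll B^{n+1}/T+B^n.
\end{equation}

\begin{prop}
Part \textup{(1)} of Theorem A holds.
\end{prop}

\begin{proof}
Let $\eta>0$. By \eqref{sieve}, there is a finite set $S$ of primes different from $p$ such that $S(x)\subset S$ outside a set of upper density at most $\eta$. Choose finitely many products of $q$-balls, for $q\in S$, which cover all but a proportion $\eta$ of the primitive vectors in $\prod_{q\in S}\Z_q^{n+1}$.

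Fix one of these products. By Proposition \ref{formula}, there is a matrix $A$ such that $h(t)=F_p(x)+A$ for all primitive integral $x\in\widetilde\Omega$ in the product with $S(x)\subset S$. As $B\to\infty$, the primitive integral vectors with $|x|\le B$ equidistribute among the primitive vectors of $\prod_{v\in S\cup\{p\}}\Z_v^{n+1}$. By Lemma \ref{measure}, the upper limit in Theorem A is thus at most $mp^{-k-1}+O(\eta)$, with an implied constant independent of $\eta$. Let $\eta$ tend to zero. The assertion on non-degeneracy follows on letting $k$ tend to infinity.
\end{proof}

\subsection{Power saving}
Here we prove part (2) of Theorem A. The point is that the corrections $F_q$ usually depend on $x$ to a small modulus. Put
\[Q(x)=\prod_{q\in S(x)}q^{\ord_q\Delta(x)+1+a_q}.\]

\begin{lm}\label{small}
There exists $\delta_1>0$ such that $Q(x)>B^{1/2}$ for only $O(B^{n+1-\delta_1})$ primitive integral vectors with $|x|\le B$ and $\Delta(x)\ne0$.
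\end{lm}

\begin{proof}
By \eqref{sieve}, we may assume that the primes in $S(x)$ are at most $B^{1/8}$. Let $D(x)=\prod_{q\in S(x)}q^{\ord_q\Delta(x)}$. For $q\in S(x)$ prime to $N$, we have $q\mid\Delta(x)$ and $a_q=0$. Hence $Q(x)\ll D(x)^2$. If $Q(x)>B^{1/2}$ and $B$ is large, then $D(x)$ has a divisor $d$ with $B^{1/8}<d\le B^{1/4}$.

Let $\beta(d)$ be the proportion of $x$ modulo $d$ such that $d\mid\Delta(x)$ and $x\bmod q\in Y$ for all $q\mid d$ prime to $N$. The function $\beta$ is multiplicative. The codimension of $Y$ gives $\beta(q^j)\ll q^{-2}$. Put $\kappa=\deg\Delta$. After a unimodular change of variables, $x_0^\kappa$ occurs in $\Delta$. Fixing the other variables and factoring $\Delta$ over $\overline\Q_q$ gives $\beta(q^j)\ll q^{-j/\kappa}$. Both bounds are uniform in $q$ and $j\ge1$, and together they yield
\[\beta(q^j)\ll q^{-3/2-j/(4\kappa)}.\]
So the series $\sum_d\beta(d)d^{1/(8\kappa)}$ converges. The number of remaining vectors is therefore
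\[\ll B^{n+1}\sum_{B^{1/8}<d\le B^{1/4}}\beta(d)\ll B^{n+1-1/(64\kappa)}.\qedhere\]
\end{proof}

\begin{prop}
Part \textup{(2)} of Theorem A holds.
\end{prop}

\begin{proof}
The \emph{type} of $x$ consists of the set $S(x)$ and the $q$-balls of $x$ for $q\in S(x)$. A type determines $Q=Q(x)$ and the class of $x$ modulo $Q$. Distinct $q$-balls are disjoint, and for $q\nmid N$ those which reduce into $Y$ have total measure $O(q^{-2})$. Hence
\begin{equation}\label{types}
\sum_{\text{types}}Q^{-(n+1)}\le\prod_{q\nmid N}\big(1+O(q^{-2})\big)<\infty.
\end{equation}

By Lemma \ref{small}, we need only consider types with $Q\le B^{1/2}$. Choose $j$ with $p^j\le B^{1/2}<p^{j+1}$, and put $k=\lfloor(j-c)/a\rfloor$, with $a,c$ as in Proposition \ref{formula}. On a given type, $h(t)=F_p(x)+A$ for some $A\in\Qp$. If $h(t)=0$, then $x$ lies in
\[W=\{x\in\widetilde\Omega:F_p(x)+A\in p^k\Zp\}.\]
For large $B$, this set is a union of classes modulo $p^j$. By Lemma \ref{measure} with $m=1$, its measure is $O(p^{-k})$, uniformly in $A$. As $Qp^j\le B$, the type contributes $O(B^{n+1}Q^{-(n+1)}p^{-k})$ vectors. We sum over the types by \eqref{types}, and conclude since $p^{-k}\ll B^{-1/(2a)}$.
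\end{proof}

\section{Non-vanishing in codimension two}

\noindent This section applies Theorem A to two classical families of one-cycles on threefolds. Thus $r=2$ and $\nu=3$.

\subsection{Gross--Schoen cycles}
We prove Theorem B.

Let $C\to S$ be a smooth projective family of curves of genus $g\ge3$ over a smooth base. Put $\xi=c_1(\omega_{C/S})/(2g-2)$. On the triple fibre product $X$, let $\xi_1,\xi_2,\xi_3$ be the pull-backs of $\xi$, and let $D_{ij}$ and $D_{123}$ be the diagonals. The canonical Gross--Schoen cycle is
\[\Gamma=D_{123}-D_{12}\xi_3-D_{13}\xi_2-D_{23}\xi_1+\xi_1\xi_2+\xi_1\xi_3+\xi_2\xi_3.\]
It is homologically trivial on the fibres (cf.\ \cite{GS}). Its three push-forwards to $C\times_SC$ vanish. By the K\"unneth formula, its class $z$ therefore has coefficients in $(H^1)^{\otimes3}(2)$. This summand is primitive for $L=(2g-2)(\xi_1+\xi_2+\xi_3)$. The hypothesis (wt) holds, and $V_t$ is ordinary whenever the curve has good ordinary reduction. It remains to check (ind).

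\begin{lm}\label{pencil}
Consider a fibration of genus $g\geq3$ of a smooth complex projective surface over $\PP^1$. Suppose that it has $\delta_0$ singular fibres, each irreducible with one node, and that its Hodge bundle has degree $\lambda$. If $(8g+4)\lambda\ne g\delta_0$, then $z\ne0$ over the smooth locus.
\end{lm}

\begin{proof}
After a finite base change if necessary, $\Gamma$ extends to a cycle $\widetilde\Gamma$ on a smooth projective model of $X$ which is orthogonal to all cycles supported in fibres (cf.\ \cite{GS}). Zhang's formula (cf.\ \cite[Thm.~1.3.1 and \S4.4]{Zh}) shows that $\widetilde\Gamma\cdot\widetilde\Gamma$ is the degree of the base change times
\[\frac{3}{2g-2}\big((8g+4)\lambda-g\delta_0\big).\]

Suppose that $z=0$. By the Leray spectral sequence, the cohomology class of $\widetilde\Gamma$ vanishes above an affine open subset of the base. It is thus a Hodge class supported on finitely many fibres. By \cite[Cor.~8.2.8]{De} and the semisimplicity of polarised Hodge structures, it is a sum of push-forwards of Hodge classes of degree two from resolutions of their components. These classes are algebraic by the Lefschetz theorem. So $\widetilde\Gamma$ is homologous to a vertical cycle and $\widetilde\Gamma\cdot\widetilde\Gamma=0$, a contradiction.
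\end{proof}

\begin{proof}[Proof of Theorem B]
(1). Let $U$ be the complement of the discriminant in the space of plane curves of degree $d$. Let $\Omega$ be the set of points with smooth ordinary reduction. We may assume that it is non-empty, as it is for $p\equiv1\bmod d$ by the Fermat curve. A Lefschetz pencil has $\lambda=g=(d-1)(d-2)/2$ and $\delta_0=3(d-1)^2$. Thus
\[(8g+4)\lambda-g\delta_0=g(d-3)^2\ne0.\]
Lemma \ref{pencil} gives (ind), and Theorem A(2) applies.

(2). A Lefschetz pencil of genus $g$ on a K3 surface whose Picard group is generated by the hyperplane class has $\lambda=g+1$ and $\delta_0=6g+18$. Thus $(8g+4)\lambda-g\delta_0=2(g-1)(g-2)\ne0$, and $z\ne0$ on the stack $\cM_{g,\C}$. It remains non-zero on any smooth variety dominating $\cM_{g,\C}$, since the image of the fundamental group has finite index.

Choose an integral projective $\Z_{(p)}$-scheme $\overline S$ with a finite surjective map to $\overline{\cM}_g$ (cf.\ \cite[Thm.~16.6]{LM}), and put $n=3g-3$. Every component of its special fibre dominates $\overline{\cM}_{g,\mathbf F_p}$, and the generic curve in characteristic $p$ is ordinary (cf.\ \cite{Ko}). So the locus of singular or non-ordinary curves in the special fibre has dimension less than $n$.

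By prime avoidance, there are forms $s_1,\dots,s_n$ on $\overline S$ whose common zeros in the special fibre are finite in number and avoid this locus. There is also a form $s_0$ vanishing at none of them. After taking powers, all these forms have the same degree. They define a finite surjective map $\phi\colon\overline S\to\PP^n$.

Let $U\subset\PP^n_\Q$ be the complement of a hypersurface such that $\phi$ is \'etale and the curve is smooth over $U$. Let $X$ be the cube of the curve over $S=\phi^{-1}(U)$, viewed as a family over $U$. Then (wt) and (ind) hold by Shapiro's lemma. Let $\Omega\subset U(\Qp)$ be a non-empty compact open set reducing to $(1:0:\dots:0)$. The curves above $\Omega$ have good ordinary reduction over extensions of $\Qp$ of degree at most $\deg\phi$. There are finitely many such extensions, so (ord) holds.

By Theorem A, the rational points $t\in\Omega$ with $h(t)\ne0$ are Zariski dense in $\PP^n$. By Shapiro's lemma again, $h(t)$ is the sum of the heights of the Gross--Schoen cycles at the closed points of $\phi^{-1}(t)$, each taken over its residue field. So at least one of these heights is non-zero. The closed points thus obtained have degree at most $\deg\phi$. They are dense in $S$, as $S$ is irreducible and $\phi$ is finite.
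\end{proof}

\subsection{Lines on threefolds}
We finally consider cycles of the kind introduced by Griffiths in \cite{Gr}.

Let $d\ge3$. For $i=1,2,3$, let $f_i=l_{i1}\cdots l_{id}$ be a product of pairwise non-proportional rational linear forms in $y_{2i-1},y_{2i}$. The fourfold $\mathcal X\subset\PP^5$ defined by $f_1+f_2+f_3=0$ is smooth. It contains the pairwise disjoint planes
\[P_j=\{l_{1j}=l_{2j}=l_{3j}=0\}\qquad(1\le j\le d).\]
Let $X\to U$ be the family of its smooth hyperplane sections. For $j<d$, let $Z_j$ be the pull-back of $P_j-P_d$. On a general fibre it is a difference of two lines, and so it is homologically trivial.

\begin{prop}\label{lines}
Let $\Omega$ satisfy \textup{(ord)}. For $100\%$ of the rational points $t\in\Omega$, the $p$-adic height matrix of $Z_{1,t},\dots,Z_{d-1,t}$ has rank $d-1$.
\end{prop}

\begin{proof}
All of $H^3(X_t)$ is primitive, and (wt) holds by \cite[Thm.~9.6]{Sz}. We check (ind). Suppose that a rational combination $\alpha=\sum_jb_j([P_j]-[P_d])$ gives the zero class in $H^1(U(\C),V)$. Take a Lefschetz pencil. The pull-back of $\alpha$ vanishes on the union of its smooth fibres, so $\alpha$ lies in the image of $\bigoplus_sH_4(X_s,\Q)$, where $X_s$ runs over the nodal fibres.

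The vanishing cycles are conjugate up to sign and span $H_3(X_t,\Q)\ne0$. Each of them is therefore non-zero, and $H_4(X_s,\Q)$ is spanned by a hyperplane section. Thus $\alpha$ is a multiple of the square of the hyperplane class. As it has degree zero, $\alpha=0$. The planes are disjoint and $P_j\cdot P_j=d^2-3d+3\ne0$, so all the $b_j$ vanish. Theorem A(1) now applies.
\end{proof}

Such sets $\Omega$ exist for every $d$. For instance, let $p\equiv1\bmod d$ and choose $f_i\equiv y_{2i-1}^d-y_{2i}^d\bmod p$. The sections congruent to $y_6=0$ then reduce to a diagonal threefold, which is ordinary by Stickelberger's theorem.

\end{document}
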